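\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Le}{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\title[Three-dimensional Landau Hamiltonian at any flux]{Absence of
eigenvalues for the three-dimensional Landau Hamiltonian perturbed by an
arbitrary periodic potential, at any flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
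Let $\Gamma$ be a lattice in $\R^3$ and $B$ a constant magnetic field,
of any strength and direction. We show that the Landau Hamiltonian
perturbed by any $\Gamma$-periodic potential in $L^{3/2}_{loc}$ has no
eigenvalue. The same holds for every smooth periodic magnetic field whose
mean has a Diophantine direction. The method also gives the continuity of
the integrated density of states for every bounded stationary potential
in dimension $d\le4$, provided the constant magnetic field has a kernel.
\vskip.4cm\noindent\textsc{R\'esum\'e.}
Soient $\Gamma$ un r\'eseau de $\R^3$ et $B$ un champ magn\'etique
constant, d'intensit\'e et de direction quelconques. Nous montrons que le
hamiltonien de Landau perturb\'e par un potentiel $\Gamma$-p\'eriodique
arbitraire dans $L^{3/2}_{loc}$ n'a aucune valeur propre. Il en va de
m\^eme pour tout champ p\'eriodique lisse dont la moyenne a une direction
diophantienne. La m\'ethode donne aussi la continuit\'e de la densit\'e
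d'\'etats int\'egr\'ee pour tout potentiel stationnaire born\'e en
dimension $d\le4$, d\`es que le champ constant a un noyau.
\end{abstract}
\maketitle

On $L^2(\R^3)$, consider the operator
\begin{equation}\label{eq:H}
 H=(-i\nabla-A)^2+V,\qquad B=\curl A,
\end{equation}
where $A$ is smooth and real. For constant $B$, this is the Landau
Hamiltonian perturbed by $V$. Fix a lattice $\Gamma$ of full rank, with
fundamental cell $\cC$ and dual lattice $\Gamma^*$. Let $L^p_\Gamma$
denote the space of $\Gamma$-periodic functions in $L^p_{loc}$. We take
$V$ real and in $L^{3/2}_\Gamma$, which allows Coulomb singularities. By
the Sobolev and diamagnetic inequalities, $V$ has form bound zero with
respect to $(-i\nabla-A)^2$, and $H$ is defined as a form sum. Up to
unitary equivalence, it depends on $A$ only through $B$.

The central statement of this paper is
\begin{Th}\label{th:1}
Let $B$ be constant. For every lattice $\Gamma$ and every real
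$V\in L^{3/2}_\Gamma$, the operator $H$ has no eigenvalue.
\end{Th}
\noindent The potential need not be generic, and no arithmetic relation
between $B$ and $\Gamma$ is required.

The field may also vary. Let $B$ be smooth and $\Gamma$-periodic, and
write
\[
 B(x)=b\,e+\sum_{k\in\Gamma^*\setminus\{0\}}B_k\,e^{ik\cdot x},
 \qquad b\ge0,\quad e\in\R^3,\quad|e|=1 .
\]
If $b=0$, the vector $e$ may be chosen freely. Assume that
\begin{equation}\label{eq:N}
 \forall N\ge1,\ \exists C_N,\ \forall k\in\Gamma^*\setminus\{0\},\qquad
 |B_k|\le C_N|k\cdot e|^N .
\end{equation}
\begin{Th}\label{th:2}
Under~\eqref{eq:N}, for every real $V\in L^{3/2}_\Gamma$, the operator $H$
has no eigenvalue. If, in addition, the flux is rational, i.e.\
$b\,e\cdot(\gamma\times\gamma')\in2\pi\Q$ for all
$\gamma,\gamma'\in\Gamma$, then its spectrum is purely absolutely
continuous.
\end{Th}
\noindent Condition~\eqref{eq:N} is trivially true for constant $B$, so
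Theorem~\ref{th:2} contains Theorem~\ref{th:1}. It holds for \emph{every}
smooth $B$ when $e$ is Diophantine, i.e.\ $|k\cdot e|\ge c|k|^{-m}$ on
$\Gamma^*\setminus\{0\}$ for some $c,m>0$. This covers almost every value
of the mean field, as well as the value $0$. When $e$ is parallel to a
lattice vector, or when $B$ is a trigonometric polynomial,
\eqref{eq:N} only says that $B_k=0$ for $k\perp e$.

For bounded potentials, periodicity can be dropped and one more dimension
can be reached. On $\R^d$, let $A_0$ be a real antisymmetric linear map.
It is the vector potential of a constant field, which is called
\emph{degenerate} if $\ker A_0\ne\{0\}$. Let $\Gamma\subset\R^d$ act on a
standard probability space $\Omega$ by measure preserving maps
$\theta_\gamma$. A measurable function $(\omega,x)\mapsto f_\omega(x)$ is
\emph{stationary} if $f_{\theta_\gamma\omega}(x)=f_\omega(x+\gamma)$. For
$V$ real, bounded and stationary, the integrated density of states of
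$H_\omega=(-i\nabla-A_0)^2+V_\omega$ is
\[
 N(E)=|\cC|^{-1}\,\E\,\Tr\big(\one_\cC\,\one_{(-\infty,E]}(H_\omega)\,
 \one_\cC\big).
\]
\begin{Th}\label{th:3}
Let $2\le d\le4$ and let the field be degenerate (possibly zero). For every
real, bounded, stationary $V$, the function $N$ is continuous. If $V$ is
periodic, the operator has no eigenvalue.
\end{Th}
\noindent The assumption on the field is necessary: for a non-degenerate
field and $V=0$, the function $N$ jumps at the Landau levels.

In the plane and at rational flux, Klopp~\cite{Kl} proved absolute
continuity for a generic continuous periodic $V$, and asked whether
eigenvalues occur only for constant $V$. Danilov~\cite{Da} found
non-constant potentials with an eigenvalue. By Theorem~\ref{th:1}, there
is no exceptional potential in three dimensions.

For $B=0$, absolute continuity is due to Thomas~\cite{Th}; see~\cite{Sh}
for potentials in $L^{d/2}_{loc}$. Sobolev~\cite{So} treated periodic $A$,
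that is, fields of mean zero. If $B$ is constant and parallel to a lattice
vector, as it is at rational flux, Thomas's argument carries over for
bounded $V$, and we regard that case as known; for the band structure at
rational flux, see~\cite{El}. These arguments rest on Floquet theory. For
a general direction of $B$, the magnetic translations of $\Gamma$ do not
commute and none of them moves along the field. We know of no earlier
result that excludes eigenvalues for all $V$ in this situation.

The continuity of $N$ for continuum operators is Problem~14 in Simon's
list~\cite{Si00}. For $B=0$ and $d\le3$, it was proved by Bourgain and
Klein~\cite{BK}, who also obtained a logarithmic modulus of continuity;
see~\cite{KT} for singular potentials. Their argument stops short of $d=4$
and does not include a magnetic field. To our knowledge, the case $d=4$ of
Theorem~\ref{th:3} is new even for $B=0$.

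We do not claim absolute continuity at irrational flux. Periodic fields
that violate~\eqref{eq:N}, and the dimensions $d\ge5$, are left open.

\vskip.2cm
As in~\cite{Th}, we use complex momenta. We do not, however, try to invert
the resulting operators. We show that the dimension per unit volume of
their kernel does not depend on the momentum, and then that it is small
when the imaginary part of the momentum is large. The dimension is that of
von Neumann, as in~\cite{At}. The subharmonicity we use goes back to
Brown~\cite{Br}; it was brought into the study of the density of states,
in another form, by Craig and Simon~\cite{CS}.

We first put the two settings in a common form. In that of
Theorem~\ref{th:3}, choose a unit vector $e\in\ker A_0$ and set $a=0$. In
that of Theorem~\ref{th:2}, let $\Omega$ be a point and set
\begin{equation}\label{eq:a}
 A_0(x)=\frac b2\,e\times x,\qquad
 a(x)=\sum_{k\cdot e\ne0}a_k\,e^{ik\cdot x},\qquad
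 a_k=\frac{B_k\times e}{i\,k\cdot e}.
\end{equation}
By~\eqref{eq:N} and the smoothness of $B$,
\begin{equation}\label{eq:ak}
 \sum_{k\cdot e\neq0}|a_k|\,|k|^N|k\cdot e|^{-N'}<\infty
 \qquad\text{for all }N,N'\ge0 .
\end{equation}
So $a$ is smooth, real and periodic. Since $k\cdot B_k=0$, we have
$ik\times a_k=B_k$; hence we may take $A=A_0+a$.

In both settings $A_0(e)=0$ and $a\cdot e=0$. Choose orthonormal
coordinates $x=(x',x_d)$ in which $e$ is the last basis vector, and put
\[
 \Pi=-i\nabla-A_0,\qquad H_0=\Pi^2 .
\]
Then $\Pi_d=-i\partial_d$ commutes with the other components of $\Pi$. Let
$\cD$ be the form domain of $H_0$. The magnetic translations
\[
 U_\alpha u(x)=e^{iA_0(x)\cdot\alpha}u(x+\alpha),\qquad\alpha\in\R^d,
\]
commute with $\Pi$.

Let $\cM$ be the von Neumann algebra of essentially bounded measurable
families $X=(X_\omega)$ of operators on $L^2(\R^d)$ such that
$U_\gamma X_\omega U_\gamma^*=X_{\theta_\gamma\omega}$ for
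$\gamma\in\Gamma$. It acts on $L^2(\Omega\times\R^d)$, and we drop $\omega$
from the notation. It contains the bounded stationary functions and the
bounded functions of $H$ and $H_0$. The formula
\[
 \tr X=|\cC|^{-1}\,\E\,\Tr(\one_\cC X\one_\cC),\qquad X\ge0,
\]
defines a faithful normal semifinite trace on $\cM$ (see
e.g.~\cite{LPV}; the phases in $U_\gamma$ play no role).

For $f$ stationary, let $\|f\|_p^p=|\cC|^{-1}\E\int_\cC|f|^p$. For
$X\in\cM$, let $\|X\|_\HS^2=\tr(XX^*)=\tr(X^*X)$. When this number is
finite, $\one_\cC X$ is Hilbert--Schmidt, so $X$ has an integral kernel,
and
\[
 [X](x)=\Big(\int|X(x,y)|^2dy\Big)^{1/2}
\]
is stationary. For $f$ a function and $Y$ an operator, one has
\begin{equation}\label{eq:rules}
 \begin{gathered}
 \|X\|_\HS=\|[X]\|_2,\qquad [fX]=|f|\,[X],\\
 [X+Y]\le[X]+[Y],\qquad[XY]\le\|Y\|\,[X].
 \end{gathered}
\end{equation}
We also recall the diamagnetic bound (see~\cite[\S15]{Si79}): on $\R^n$,
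for $U$ real and bounded,
\begin{equation}\label{eq:heat}
 \big|e^{-t((-i\nabla-A)^2+U)}(x,y)\big|\le
 e^{t\sup|U|}(4\pi t)^{-n/2}.
\end{equation}
In particular, $\tr\one_{[0,\lambda]}(H_0)<\infty$ for every $\lambda$.

If the orthogonal projection $Q$ onto a closed subspace $\cK$ belongs to
$\cM$, we set $\dim\cK=\tr Q$. If $X\in\cM$ is injective on $\cK$, the
polar decomposition of $XQ$ shows that
\begin{equation}\label{eq:dim}
 \dim\overline{X\cK}=\dim\cK .
\end{equation}

Fix $E\in\R$. For $z\in\C$, let $H(z)=(\Pi-a+ze)^2+V$, a closed sectorial
form on $\cD$. As $a\cdot e=0$,
\begin{equation}\label{eq:Hz}
 H(z)-E=(\Pi+ze)^2-2a\cdot\Pi+W,\qquad
 W=V+|a|^2+i\operatorname{div}a-E .
\end{equation}
Define
\[
 \cK(z)=\ker(H(z)-E),\qquad n(z)=\dim\cK(z).
\]
Thus $n(0)=\tr\one_{\{E\}}(H)$ is the jump of the integrated density of
states at $E$. The theorems above are corollaries of
\begin{Th}\label{th:4}
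The number $n(z)$ is finite and does not depend on $z\in\C$.
\end{Th}
\noindent together with the next two lemmas.
\begin{Le}\label{le:1}
In the setting of Theorem~\ref{th:2}, $\inf_{\tau>0}n(i\tau)=0$.
\end{Le}
\begin{Le}\label{le:2}
In the setting of Theorem~\ref{th:3}, $\inf_{\tau>0}n(i\tau)=0$.
\end{Le}
\noindent Indeed, these statements give $n(0)=0$ for every $E$. So the
integrated density of states is continuous. When $\Omega$ is a point, the
faithfulness of the trace gives $\one_{\{E\}}(H)=0$, so $E$ is not an
eigenvalue.

At rational flux, the $U_\gamma$ commute on a sublattice of finite index.
Then $H$ is a direct integral, over a torus, of an analytic family of
self-adjoint operators with compact resolvent. Such an integral has no
singular continuous spectrum~\cite{FS}. This yields the last assertion of
Theorem~\ref{th:2}.

\begin{proof}[Proof of Theorem~\ref{th:4}]
For real $t$, one has $H(z+t)=e^{-itx_d}H(z)e^{itx_d}$. Conjugation by
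$e^{itx_d}$ multiplies each $U_\gamma$ by a constant phase. Therefore it
preserves $\cM$, and it clearly preserves $\tr$. Hence $n$ is constant on
horizontal lines.

Let $S=(H_0+1)^{-1/2}$ and
\[
 K(z)=S\,\big(H(z)-E-H_0-1\big)\,S .
\]
This is a polynomial in $z$ with coefficients in $\cM$, and
$\cK(z)=S\ker(1+K(z))$. By~\eqref{eq:dim}, $n(z)=\dim\ker(1+K(z))$.

Fix $R>0$. The form $H(z)-E-H_0-1$ has relative bound zero with respect to
$H_0$, uniformly for $|z|\le R$. Put $F=\one_{[0,\lambda]}(H_0)$ and
$F'=1-F$. For $\lambda$ large, we then have $\|F'K(z)F'\|\le1/2$ on
$|z|\le R$. The Schur complement
\[
 M(z)=F(1+K)F-FKF'\,(1+F'KF')^{-1}F'KF
\]
is holomorphic on $|z|<R$, with values in the algebra $F\cM F$, on which
the trace is finite. The operator $F$ maps $\ker(1+K(z))$ bijectively onto
the kernel of $M(z)$ in $\operatorname{Ran}F$. So the latter has dimension
$n(z)$, and $n(z)\le\tr F<\infty$.

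From now on we compute in $F\cM F$. For $0<\varepsilon\le1/2$, let
\[
 u_\varepsilon(z)=\tr\log(M^*M+\varepsilon),\qquad
 r=(M^*M+\varepsilon)^{-1}.
\]
Write $\dot M=dM/dz$. Then
$\partial_{\bar z}u_\varepsilon=\tr(r\dot M^*M)$. By the cyclicity of the
trace and the identity $1-MrM^*=\varepsilon(MM^*+\varepsilon)^{-1}$,
\begin{align*}
 \partial_z\partial_{\bar z}u_\varepsilon
 &=\tr\big(r\dot M^*\dot M-rM^*\dot M\,r\dot M^*M\big)\\
 &=\varepsilon\tr\big(r\,\dot M^*(MM^*+\varepsilon)^{-1}\dot M\big)\ge0 .
\end{align*}
As $\log\varepsilon<0$, the function $u_\varepsilon/\log\varepsilon$ is
superharmonic. By the spectral theorem, it converges pointwise and
boundedly to $n$ on $|z|<R$ as $\varepsilon\to0$.

Pick $z_0,z_1$ on different horizontal lines. Let $D$ be a half-disc that
is centered at $z_0$, has a horizontal diameter $I$, and contains $z_1$ in
its interior. Choose $R$ so that $\overline D\subset\{|z|<R\}$. Let
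$\varpi$ be the harmonic measure of $D$ seen from $z_1$. Letting
$\varepsilon\to0$ in the mean value inequality, and using $n\ge0$, we get
\[
 n(z_1)\ge\int_{\partial D}n\,d\varpi\ge\varpi(I)\,n(z_0).
\]
As the radius of $D$ grows, $\varpi(I)\to1$. So $n(z_1)\ge n(z_0)$, and
the roles of the two points can be exchanged.
\end{proof}

In what follows, $c$ denotes the constant value of $n$. Both lemmas amount
to $c=0$. We begin with the shorter one.

\begin{proof}[Proof of Lemma~\ref{le:2}]
Let $m=\sup|V|$. For $L>0$, set
\[
 V^L(x)=\frac1L\int_0^LV(x+te)\,dt,\qquad
 Y^L(x)=\int_0^L\Big(1-\frac tL\Big)V(x+te)\,dt .
\]
Then $V^L-V=\partial_dY^L$ and $|Y^L|\le Lm$. Translations along $e$ form
a strongly continuous unitary group on the stationary functions with norm
$\|\cdot\|_2$. By the mean ergodic theorem, $\|V^L-V^\infty\|_2\to0$ as
$L\to\infty$, where $V^\infty$ is real, stationary, independent of $x_d$
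and bounded by $m$.

The operator
\[
 H'=\Pi_1^2+\dots+\Pi_{d-1}^2+V^\infty-E
\]
is self-adjoint and acts on the variable $x'$ only. Hence
$P=H'+(\Pi_d+i\tau)^2$ is normal, and $H(i\tau)-E=P+V-V^\infty$. Let
$F_s=\one_{[0,s]}(|P|)$; this projection depends on $\tau$.

We claim that, for $f$ bounded and stationary, $s>0$ and
$\rho\geq\max(\sqrt s,1)$,
\begin{equation}\label{eq:avg}
 \frac1\rho\int_\rho^{2\rho}\|fF_s\|_\HS^2\,d\tau\le
 C\,s^2\rho^{d-4}\,\|f\|_2^2 ,
\end{equation}
with $C$ independent of $f$, $s$ and $\rho$. Let $(\lambda,\xi)$ be the
spectral parameters of $(H',\Pi_d)$. If $\tau\in[\rho,2\rho]$ and
$|\lambda+(\xi+i\tau)^2|\le s$, then
\[
 |\xi|\le\frac s{2\rho},\qquad\lambda\le5\rho^2,\qquad
 |\lambda+\xi^2-\tau^2|\le s .
\]
The last condition confines $\tau$ to a set of length at most $s/\rho$.
Therefore
\[
 \frac1\rho\int_\rho^{2\rho}F_s\,d\tau\le
 \frac s{\rho^2}\,\exp\big(5-H'/\rho^2\big)\;
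 \one_{[0,s/2\rho]}(|\Pi_d|).
\]
By~\eqref{eq:heat} in dimension $d-1$, the kernel of the right hand side
is bounded by $C(s/\rho^2)\,\rho^{d-1}(s/\rho)$. Since
$\|fF_s\|^2_\HS=\tr(fF_s\bar f)$, the claim follows.

Let $Q$ be the projection onto $\cK(i\tau)$. Then $\|Q\|_\HS=\sqrt c$ and
$PQ=(V^\infty-V)Q$. Consequently
\begin{equation}\label{eq:far}
 \|(1-F_s)Q\|_\HS\le2m\sqrt c/s .
\end{equation}
Next, $V^L-V=i(\Pi_dY^L-Y^L\Pi_d)$ and $\|\Pi_dF_s\|\le s/2\tau$. Hence
\[
 \|F_s(V^L-V)F_s\|\le Lms/\tau .
\]
For $0<\delta<s$, we split $Q=F_sQ+(1-F_s)Q$ and obtain
\begin{align*}
 \delta\,\|(F_s-F_\delta)Q\|_\HS&\le\|F_sPQ\|_\HS
 =\|F_s(V-V^\infty)Q\|_\HS\\
 &\le\frac{Lms\sqrt c}\tau+\|(V^L-V^\infty)F_s\|_\HS
 +\frac{4m^2\sqrt c}s .
\end{align*}
Combine this with~\eqref{eq:far} and with
$\|F_\delta Q\|_\HS\le\|F_\delta\|_\HS$, and average over
$\tau\in[\rho,2\rho]$. As $d\le4$, the bound~\eqref{eq:avg} gives, for
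$\rho$ large,
\[
 \sqrt c\le C\delta+\frac{2m\sqrt c}s+\frac1\delta\Big(
 \frac{Lms\sqrt c}\rho+Cs\,\|V^L-V^\infty\|_2+\frac{4m^2\sqrt c}s\Big).
\]
Let $\rho\to\infty$, then $L\to\infty$, then $s\to\infty$, and finally
$\delta\to0$. This gives $c=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:1}]
Here $d=3$, and $W\in L^{3/2}_\Gamma$ in~\eqref{eq:Hz}. For $\tau\ge1$,
set
\[
 P=(\Pi+i\tau e)^2=H_0-\tau^2+2i\tau\Pi_3,\qquad\Lambda=1+|P| .
\]
The operator $P$ is normal, and $\Lambda^{1/2}$ has domain $\cD$. Constants
denoted by $C$ do not depend on $\tau$. We need two facts. The first is a
Sobolev inequality for operators, with a gain of a factor $\tau$.

\begin{Le}\label{le:3}
Let $X\in\cM$ with $\|X\|\le1$ and $\|X\|_\HS<\infty$. Then
$f=[\Lambda^{-1/2}X]$ satisfies
\[
 \tau\|f\|_4^4+\|f\|_6^6\le C\,\|X\|_\HS^2 .
\]
\end{Le}

\noindent The second removes the first order term from~\eqref{eq:Hz}.

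\begin{Le}\label{le:4}
For $\tau$ large, there is an invertible $G\in\cM$ with the following
properties.
\begin{enumerate}
\item Each $K\in\{G,G^{-1},G^*,(G^*)^{-1}\}$ maps $\cD$ continuously into
 itself and satisfies $\|K\|\le C$ and $\|[KX]\|_p\le C\|[X]\|_p$ for
 $2\le p<\infty$.
\item For $u,v\in\cD$, in the sense of forms,
\[
 \big|\langle(P-2a\cdot\Pi)Gu,v\rangle-\langle Pu,G^*v\rangle\big|
 \le C\,\|\Lambda^{1/2}u\|\,\|v\| .
\]
\end{enumerate}
\end{Le}

\noindent For constant $B$ one has $a=0$ and may take $G=1$, so
Theorem~\ref{th:1} does not require Lemma~\ref{le:4}. Both lemmas are
proved below; we use them now.

Write $P=J|P|$, with $J$ a unitary function of $P$, and put
$G'=(G^*)^{-1}$. The operator $G\Lambda^{-1/2}\in\cM$ is injective, with
range $\cD$. Let $Q\in\cM$ be the projection onto the preimage of
$\cK(i\tau)$ under this operator. By~\eqref{eq:dim}, $\tr Q=c$.

Take $\varphi\in\operatorname{Ran}Q$ and $u=\Lambda^{-1/2}\varphi$. Then
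$(P-2a\cdot\Pi+W)Gu=0$. We test this equation against $G'Ju$. Since
$\langle Pu,Ju\rangle=\|\varphi\|^2-\|u\|^2$, Lemma~\ref{le:4} yields
\[
 \|\varphi\|^2\le\|u\|^2+C\|\varphi\|\,\|u\|
 +\big\||W|^{1/2}Gu\big\|\,\big\||W|^{1/2}G'Ju\big\| .
\]
Therefore
\[
 \|\varphi\|^2\le C\Big(\|u\|^2+\big\||W|^{1/2}Gu\big\|^2
 +\big\||W|^{1/2}G'Ju\big\|^2\Big).
\]
This is an inequality between positive elements of $Q\cM Q$. Taking traces
and using~\eqref{eq:rules}, we get
\begin{equation}\label{eq:c}
 c\le C\big(\|f_0\|_2^2+\|Wf_1^2\|_1+\|Wf_2^2\|_1\big),
\end{equation}
where
\[
 f_0=[\Lambda^{-1/2}Q],\qquad f_1=[G\Lambda^{-1/2}Q],\qquad
 f_2=[G'\Lambda^{-1/2}JQ].
\]
Apply Lemma~\ref{le:3} to $X=Q$ and to $X=JQ$, and then the first part of
Lemma~\ref{le:4}. For $j=0,1,2$, this gives
\[
 \|f_j\|_2^2\le\|f_j\|_4^2\le C(c/\tau)^{1/2},\qquad
 \|f_j\|_6^2\le Cc^{1/3}.
\]
Given $\varepsilon>0$, write $W=W_1+W_2$ with $W_1$ bounded and
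$\|W_2\|_{3/2}\le\varepsilon$. By H\"older's inequality,
\eqref{eq:c} becomes
\[
 c\le C\,(1+\|W_1\|_2)\,(c/\tau)^{1/2}+C\varepsilon\,c^{1/3}.
\]
Letting $\tau\to\infty$ and then $\varepsilon\to0$, we find $c=0$.
\end{proof}

\begin{Rem}
The proof is unchanged if $V$ takes values in Hermitian matrices, with
$|W|$ the matrix norm. Hence, under~\eqref{eq:N}, the three-dimensional
periodic Pauli operator has no eigenvalue. In particular, it has no square
integrable zero mode.
\end{Rem}

It remains to establish Lemmas~\ref{le:3} and~\ref{le:4}. The first one is
proved by the method of Rumin~\cite{Ru} (see also~\cite{Fr}).

\begin{proof}[Proof of Lemma~\ref{le:3}]
Let $F_s=\one_{[0,s]}(\Lambda)$ and $\nu(s)=\tr F_s$; both vanish for
$s<1$. The joint density of states of $(\Pi_1^2+\Pi_2^2,\Pi_3)$ is
$dm(\lambda)\,d\xi/2\pi$. Here
$m=\frac b{2\pi}\sum_{j\ge0}\delta_{(2j+1)b}$ if $b>0$, and
$dm=d\lambda/4\pi$ on $\R_+$ if $b=0$. In either case, an interval of
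length $\ell$ has $m$-measure at most $(\ell+2b)/4\pi$.

The condition $\Lambda\le s$ implies
\[
 |\xi|\le s/2\tau,\qquad|\lambda+\xi^2-\tau^2|\le s .
\]
So $\nu(s)\le Cs^2/\tau$. If $s\le\tau^2$, this is at most $Cs^{3/2}$. If
$s>\tau^2$, then $\xi^2\le2s$, and again $\nu(s)\le Cs^{3/2}$. It follows
that
\[
 \mu(s):=\tr(\Lambda^{-1}F_s)=\frac{\nu(s)}s+\int_0^s\frac{\nu(t)}{t^2}dt
 \le C\min\Big(\frac s\tau,\ s^{1/2}\Big).
\]

The operator $F_s\Lambda^{-1/2}$ commutes with all the $U_\alpha$,
$\alpha\in\R^3$. So $[F_s\Lambda^{-1/2}]$ is a constant, equal to
$\mu(s)^{1/2}$. By~\eqref{eq:rules} and $\|X\|\le1$,
\[
 [(1-F_s)\Lambda^{-1/2}X]\ge\big(f-\mu(s)^{1/2}\big)_+ .
\]
Since $\int_0^\infty(1-F_s)\,ds=\Lambda$, we have
\begin{align*}
 \|X\|^2_\HS&=\int_0^\infty\|(1-F_s)\Lambda^{-1/2}X\|_\HS^2\,ds\\
 &\ge\frac1{|\cC|}\int_\cC\int_0^\infty
 \big(f(x)-\mu(s)^{1/2}\big)_+^2\,ds\,dx .
\end{align*}
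For $s\le C^{-1}\max(\tau f(x)^2,f(x)^4)$, one has $\mu(s)\le f(x)^2/4$,
so the integrand is at least $f(x)^2/4$. The lemma follows.
\end{proof}

The operator $G$ is a pseudodifferential gauge transformation, of the kind
used in~\cite{NU} and, for periodic operators, in~\cite{So}. We build it
from the non-commuting momenta $\Pi$.

\begin{proof}[Proof of Lemma~\ref{le:4}]
Put $h=1/\tau$, $\Xi=h\Pi$ and $p(\xi)=(\xi+ie)^2$, so that
$h^2P=p(\Xi)$. Let $\|u\|_h^2=\|u\|^2+\sum_j\|\Xi_ju\|^2$. Since
$H_0\le|P|+\tau^2$,
\begin{equation}\label{eq:hnorm}
 \|u\|_h^2\le2\,\|\Lambda^{1/2}u\|^2 .
\end{equation}
For $y\in\R^3$, the unitary operator $T_y=e^{iy\cdot\Xi}\in\cM$ is given by
\[
 T_yu(x)=e^{-ihA_0(x)\cdot y}\,u(x+hy).
\]
With $D=-i\nabla$, a direct computation gives
\begin{equation}\label{eq:T}
 \begin{gathered}
 T_yT_{y'}=e^{-ih^2A_0(y)\cdot y'}\,T_{y+y'},\qquad
 \Xi\,T_y=T_y\big(\Xi+2h^2A_0(y)\big),\\
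 D_yT_y=T_y\big(\Xi+h^2A_0(y)\big),\qquad
 p(D_y)T_y=T_y\,p\big(\Xi+h^2A_0(y)\big).
 \end{gathered}
\end{equation}

Let $\cB$ be the Banach space of pairs $(\kappa,g)$, where $\kappa\in\C$
and $g(x,y)$ is $C^1$ and $\Gamma$-periodic in $x$, with norm
\[
 |\kappa|+\int\big(\sup_x|g(x,y)|+\sup_x|\nabla_xg(x,y)|\big)(1+|y|)\,dy .
\]
To such a pair we associate the operator
$K=\kappa+\int g(x,y)T_y\,dy\in\cM$. By~\eqref{eq:T}, $K$ is bounded for
the norms $\|\cdot\|$ and $\|\cdot\|_h$. Moreover,
\[
 [KX](x)\le|\kappa|\,[X](x)+\int\sup|g(\cdot,y)|\;[X](x+hy)\,dy .
\]
So $K$ has the properties listed in the first part of the lemma, with
constants controlled by the norm of $(\kappa,g)$.

The adjoint of $K$ corresponds to $(\bar\kappa,\overline{g(x+hy,-y)})$. The
composition of operators corresponds to the twisted convolution
\[
 (g\star g')(x,y)=\int g(x,y')\,g'(x+hy',y-y')\,
 e^{-ih^2A_0(y')\cdot y}\,dy' ,
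\]
which makes $\cB$ a Banach algebra with unit $(1,0)$. If $g$ and $g'$ are
fixed, smooth, and decay rapidly in $y$ with their derivatives, then
$g\star g'$ differs from the ordinary convolution in $y$ by $O(h)$ in
$\cB$.

For a symbol $q(x,\xi)$, periodic in $x$, let $\hat q(x,\cdot)$ be the
distribution such that
$q(x,\xi)=\langle\hat q(x,y),e^{iy\cdot\xi}\rangle$. For
$u\in C_0^\infty$, define
\[
 \Op(q)u(x)=\langle\hat q(x,y),T_yu(x)\rangle ,
\]
the pairing being in $y$. In particular, $\Op(1)=1$ and
$\Op(a\cdot\xi)=a\cdot\Xi$.

Pick $\chi\in C_0^\infty(\R^3)$ equal to $1$ on $|\xi|\le2$, and set
\[
 \phi(x,\xi)=\chi(\xi)\sum_{k\cdot e\ne0}
 \frac{a_k\cdot\xi}{k\cdot(\xi+ie)}\,e^{ik\cdot x},\qquad q=e^\phi,\qquad
 G=\Op(q).
\]
The denominators have modulus at least $|k\cdot e|$. So,
by~\eqref{eq:ak}, $\phi$ is smooth. It is compactly supported in $\xi$,
does not depend on $h$, and satisfies
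\begin{equation}\label{eq:transport}
 (\xi+ie)\cdot D_xq=\chi\,q\;a\cdot\xi .
\end{equation}
Both $G$ and $\Op(e^{-\phi})$ come from fixed elements of $\cB$. Their
product, in either order, is $1+O(h)$ in $\cB$. By a Neumann series, for
$h$ small, $G$ is invertible and $G^{-1}$ comes from a bounded family in
$\cB$. This proves the first part of the lemma.

For the second part, let $g(x)$ be smooth and periodic, and let
$u\in C_0^\infty$. We use
\[
 p(\Xi)\,g=g\,p(\Xi)+2h\,Dg\cdot(\Xi+ie)-h^2\Delta g
\]
and~\eqref{eq:T}. They show that
\begin{multline*}
 \big(p(\Xi)-2h\,a\cdot\Xi\big)\,gT_yu-gT_y\,p(\Xi)u\\
 =2h\big(Dg\cdot(D_y+ie)-g\,a\cdot D_y\big)T_yu
 +O\big(h^2(1+|y|)^2\|g\|_{C^2}\|u\|_h\big),
\end{multline*}
where the remainder is measured in $L^2$. Apply this with
$g=\widehat{(q-1)}(\cdot,y)$, integrate in $y$, and add the contribution
$-2h\,a\cdot\Xi u$ of the constant part of $q$. By~\eqref{eq:transport},
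the result is
\begin{equation}\label{eq:comm}
 h^2\big((P-2a\cdot\Pi)G-GP\big)u=-2h\Op(\sigma)u+O(h^2\|u\|_h),
\end{equation}
where $\sigma=(1-\chi)\,q\;a\cdot\xi$.

We estimate $\Op(\sigma)$ in two ways. First, $\sigma-a\cdot\xi$ is smooth
and compactly supported in $\xi$, so
\begin{equation}\label{eq:s1}
 \|\Op(\sigma)u\|\le C\|u\|_h .
\end{equation}
Second, the zeros of $p$ lie on $|\xi|=1$, where $\sigma$ vanishes
identically. So $r=\sigma/p$ is a smooth symbol of order $-1$ in $\xi$. For
such a symbol on $\R^3$, $\hat r$ is a function, and
\[
 \sup_x|\hat r(x,y)|\le C_N\,|y|^{-2}(1+|y|)^{-N}\qquad\text{for all }N
\]
(see~\cite[Ch.~VI, \S4]{St}). Since $\hat\sigma=p(-D_y)\hat r$, the last
identity in~\eqref{eq:T} gives
\[
 \Op(\sigma)u=\int\hat r(x,y)\,T_y\,p\big(\Xi+h^2A_0(y)\big)u\,dy .
\]
Hence
\begin{equation}\label{eq:s2}
 \|\Op(\sigma)u\|\le C\|p(\Xi)u\|+Ch^2\|u\|_h .
\end{equation}
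By density, \eqref{eq:s1} and~\eqref{eq:s2} hold on the domain of $H_0$.

Now split $u=u_1+u_2$, where $u_1=\one_{[0,4]}(h^2H_0)u$. This projection
commutes with $p(\Xi)$. On its range, $|p(\Xi)|\le9$. On the orthogonal
complement, $|p(\Xi)|\ge h^2H_0-1\ge\frac35(1+h^2H_0)$. As
$|p(\Xi)|\le h^2\Lambda$, we obtain
\[
 \|p(\Xi)u_1\|\le3h\,\|\Lambda^{1/2}u\|,\qquad
 \|u_2\|_h\le2h\,\|\Lambda^{1/2}u\| .
\]
Apply~\eqref{eq:s2} to $u_1$ and~\eqref{eq:s1} to $u_2$. Together
with~\eqref{eq:hnorm}, this gives
$\|\Op(\sigma)u\|\le Ch\|\Lambda^{1/2}u\|$. Then~\eqref{eq:comm} reads
\[
 \|(P-2a\cdot\Pi)Gu-GPu\|\le C\,\|\Lambda^{1/2}u\|,\qquad u\in C_0^\infty .
\]
Since $C_0^\infty$ is dense in $\cD$, and $G$ and $G^*$ are continuous on
$\cD$, the second part of the lemma follows.
\end{proof}

\end{document}
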